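\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\overline{\mathbb H}}
\newcommand{\bR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\un}{\mathbf 1}
\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{\bf THE POLAR SETS OF SCHRAMM-LOEWNER EVOLUTION.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1944, S. Kakutani characterized by a capacity the sets that Brownian motion can hit. For the Schramm-Loewner evolution, moment estimates give a necessary condition and a sufficient condition, which do not match. We close this gap for every $\kappa\in(0,8)$: the probability that chordal SLE$_\kappa$ hits a Borel subset of the closed half-plane is comparable to an explicit capacity, with constants that depend on $\kappa$ alone. In particular, an interior set is polar if and only if its Riesz capacity of order $1-\kappa/8$ vanishes. We deduce a Wiener test, a criterion for intersections of independent curves that covers the critical case, and the polar sets of the frontier of a Brownian excursion. The proof adapts the size-biasing argument used by T. Duquesne to discard the thin points of Galton-Watson trees.
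\end{abstract}

\section{Introduction.}

A deterministic set is polar for a random set if the two are almost surely disjoint. S. Kakutani \cite{Ka} showed that the polar sets of Brownian motion are those of zero capacity, and I. Benjamini, R. Pemantle and Y. Peres \cite{BPP} turned this into a scale-invariant two-sided estimate. The corresponding result for percolation on trees is due to R. Lyons \cite{Ly}. Y. Peres \cite{Pe} used it to reduce intersection problems to fractal percolation; see B. Schapira \cite{Sp} for a recent result of this type on critical percolation in high dimension.

For the curves SLE$_\kappa$ of O. Schramm \cite{Sc}, hitting probabilities of small discs are well understood. Interior points were studied by S. Rohde and O. Schramm \cite{RS}, V. Beffara \cite{Be}, and G. Lawler with B. Werness \cite{LW} and with M. Rezaei \cite{LR}. Boundary points were studied in \cite{AK,AS,SZ}, and M. Rezaei and D. Zhan \cite{RZ} gave bounds covering both cases. For a closed set $A$ in a fixed compact part of the open half-plane, these estimates yield
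\begin{equation}\label{old}
c\,\Cp_{1-\kappa/8}(A)\le \bP(\text{SLE}_\kappa\text{ hits }A)\le C\,\mathcal H^{1-\kappa/8}_\infty(A),
\end{equation}
where $\Cp_a$ is the Riesz capacity with kernel $|z-w|^{-a}$ and $\mathcal H^a_\infty$ is the Hausdorff content. The two sides are not comparable. For instance, (\ref{old}) does not decide whether a self-similar Cantor set of dimension $1-\kappa/8$ is polar. The usual argument for Markov processes, which restarts the process when it first hits $A$, breaks down because the past of the curve may hide the rest of $A$ from the tip. The exact Hausdorff gauge of SLE has recently been found \cite{OA,Zh26}, but that result concerns the size of the curve rather than the sets it hits. To our knowledge, no characterization of the polar sets was available for any $\kappa\in(0,8)$. The purpose of this paper is to give one.

We fix $\kappa\in(0,8)$; for larger $\kappa$ the curve fills space. We denote by $\bH$ the open upper half-plane and we set $E=\cH\setminus\{0\}$. Let $\gamma$ be a chordal SLE$_\kappa$ from $0$ to $\infty$ in $\bH$. We use the same letter for its range, and probability measures are understood to be completed. We set
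$$\alpha=1-\frac\kappa8,\qquad \beta=\frac8\kappa-1,\qquad
\Gamma(z,w)=\frac{(|z|+|w|)^\beta}{|z-w|^\alpha\,|z-\bar w|^{\beta-\alpha}},\quad z,w\in E .$$
Note that $0<\alpha<\beta$ and $\Gamma\ge1$. The capacity of a Borel set $A\subset E$ is
$$\Cp(A)=\sup_\mu\Big(\iint\Gamma(z,w)\,\mu(dz)\mu(dw)\Big)^{-1},$$
where $\mu$ ranges over the probability measures carried by $A$.

\begin{theorem}\label{main}
There are $c,C\in(0,\infty)$, depending only on $\kappa$, such that for every Borel set $A\subset E$,
\begin{equation}\label{maineq}
c\,\Cp(A)\le\bP(\gamma\cap A\ne\emptyset)\le C\,\Cp(A).
\end{equation}
In particular, a Borel set $A\subset\bH$ is polar iff $\Cp_{1-\kappa/8}(A)=0$, and a Borel set $A\subset\bR\setminus\{0\}$ is polar iff $\Cp_{8/\kappa-1}(A)=0$.
\end{theorem}

The lower bound is the classical second moment argument; the upper bound is the new part. For $j\in\mathbb Z$, we write $A_j=A\cap\{2^j\le|z|\le2^{j+1}\}$.

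\begin{corollary}\label{cor}
Let $A\subset E$ be a Borel set.
\begin{itemize}
\item[(i)] The set $\gamma\cap A$ is a.s.\ unbounded if $\sum_{j\ge0}\Cp(A_j)=\infty$, and a.s.\ bounded otherwise.
\item[(ii)] Let $\gamma^1,\dots,\gamma^n$ be independent SLE curves with parameters $\kappa_i\in(0,8)$, and set $a=\sum_i(1-\kappa_i/8)$. If $A$ lies in a compact set $H\subset\bH$, then $\bP(\gamma^1\cap\dots\cap\gamma^n\cap A\neq\emptyset)$ is comparable to $\Cp_a(A)$, with constants depending only on $H$ and the $\kappa_i$. Hence the curves have a common point in $\bH$ with positive probability iff $a<2$.
\item[(iii)] If $A\subset\bH$, the right frontier of a Brownian excursion from $0$ to $\infty$ in $\bH$ meets $A$ with positive probability iff $\Cp_{2/3}(A)>0$.
\end{itemize}
\end{corollary}

\begin{remark}
Sets of finite $\alpha$-dimensional Hausdorff measure have zero $\alpha$-capacity, so the Cantor sets mentioned above are polar. By (ii), three independent SLE$_{8/3}$, four SLE$_4$ or eight SLE$_6$ have no common point in $\bH$. For $\kappa\le4$ and the region below a sufficiently regular graph, an integral test of type (i) is due to O. Schramm and W. Zhou \cite{SZ}. \hfill$\square$
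\end{remark}

\begin{remark}
In his proof of Hawkes's conjecture, T. Duquesne \cite{Du} covers the points around which the branching measure stays small at all scales. By means of the size-biased tree of \cite{LPP}, he writes the expected size of the cover as a probability along the spine. This probability is small because every generation offers a new chance to graft a large mass. We follow the same plan. The spine is SLE conditioned to reach a point $x$, and the grafted masses are the parts of $A$ in annuli around $x$ that remain accessible to the curve (Proposition \ref{thin}). The main change is that each square of the cover is weighted by the capacity of the piece of $A$ it contains, instead of by a gauge function. The thin points are then absorbed in an induction, as in a good-$\lambda$ inequality. \hfill$\square$
\end{remark}

\section{Notation and preliminary estimates.}

The letters $c,C$ denote positive finite constants that depend only on $\kappa$ and may change from line to line. We write $u\asymp v$ if $cv\le u\le Cv$. Open and closed discs are denoted by $B(x,r)$ and $\overline B(x,r)$. For $x\in\cH$ and $r>0$, we set
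$$\varphi_x(r)=r^\alpha\,(r\vee\im x)^{\beta-\alpha}.$$
Then $\varphi_x(|x|)=|x|^\beta$, and $\varphi_x(r)\le\varphi_x(\lambda r)\le\lambda^\beta\varphi_x(r)$ for $\lambda\ge1$.

We refer to \cite{La,RS} for the following facts. Let $W$ be the canonical continuous process started at $0$, with right-continuous filtration $(\cF_t)$. Let $g_t(z)$ solve $\partial_tg_t=2/(g_t-W_t)$, $g_0(z)=z$, and set $f_t=g_t-W_t$. The solution exists up to the time $T_z$ at which $f_t(z)$ reaches $0$. The hull is $K_t=\{z\in\cH:T_z\le t\}$. Under $\bP$, the process $W/\sqrt\kappa$ is a Brownian motion and the hulls are generated by the continuous curve $\gamma$, which tends to $\infty$ and never returns to $0$. For $x\in E$, we set
$$\delta_t(x)=\dist(x,K_t),\qquad \tau(x,r)=\inf\{t:\delta_t(x)\le r\},$$
with $\delta_\infty(x)=0$. On $[0,T_x)$, $\delta_t(x)$ equals $\dist(x,\gamma[0,t])$ and is continuous. After time $t$, the curve does not enter the interior of $K_t$ relative to $\cH$. Therefore
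\begin{equation}\label{enter}
\gamma\cap B(x,r)\neq\emptyset\ \Longrightarrow\ \tau(x,r)<T_x\ \Longrightarrow\ \dist(x,\gamma)\le r .
\end{equation}
We use the cases $n=1,2$ of \cite[Theorem 1.1]{RZ}: for distinct $z,w\in E$ and $r>0$,
\begin{align}
\bP\big(\dist(z,\gamma)\le r\big)&\le C\,|z|^{-\beta}\varphi_z(r),\label{one}\\
\bP\big(\dist(z,\gamma)\le r,\ \dist(w,\gamma)\le r\big)&\le C\,\frac{\varphi_z(r)\,\varphi_w(r)}{|z|^\beta\,\varphi_w(|w|\wedge|z-w|)}.\label{two}
\end{align}

For $x\in E$ and $t<T_x$, we set
$$m_t(x)=|f_t'(x)|^\alpha\Big(\frac{\im f_t(x)}{\im x}\Big)^{\beta-\alpha}|f_t(x)|^{-\beta},$$
and $m_t(x)=0$ for $T_x\le t\le\infty$. The ratio of imaginary parts equals $\exp(-\int_0^t2|f_s(x)|^{-2}ds)$. This defines it for real $x$ too, and it then equals $f_t'(x)$. Up to normalization, $m(x)$ is the usual Green function martingale. Since $\kappa\beta=8\alpha=8-\kappa$, It\^o's formula gives
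\begin{equation}\label{ito}
dm_t(x)=\beta\,m_t(x)\re\big(1/f_t(x)\big)\,dW_t,\qquad t<T_x .
\end{equation}

\begin{lemma}\label{koebe}
Let $t<T_x$, $f=f_t$, $\delta=\delta_t(x)$ and $0<r\le\delta/100$.
\begin{itemize}
\item[(i)] We have $\delta|f'(x)|\le4|f(x)|$, and $m_t(w)\asymp m_t(x)$ for $w\in\cH\cap\overline B(x,\delta/100)$.
\item[(ii)] We have $m_t(x)\varphi_x(r)\le C(r|f'(x)|/|f(x)|)^\alpha$. In particular, $m_t(x)\varphi_x(\delta)\le C$.
\item[(iii)] For a stopping time $\sigma$, on the event $\{\delta_\sigma(x)\ge100r\}$,
$$\bP\big(\dist(x,\gamma)\le r\mid\cF_\sigma\big)\le C\,m_\sigma(x)\varphi_x(r).$$
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} by Schwarz reflection, $f$ is univalent on $B(x,\delta)$, and it omits $0$. Koebe's theorems give the first inequality of (i). They also give $|f'(w)|\asymp|f'(x)|$ and $|f(w)|\asymp|f(x)|$ for $w$ as in (i).

If $\im x\le\delta/10$, then $w$ and $\bar w$ lie in $B(x,\delta/2)$, so
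$$\frac{\im f(w)}{\im w}=\frac{|f(w)-f(\bar w)|}{|w-\bar w|}\asymp|f'(x)|.$$
If $\im x>\delta/10$, then $f$ maps $B(x,\delta/10)$ into $\bH$. Harnack's inequality gives $\im f(w)\asymp\im f(x)$ and $\im w\asymp\im x$, and the one-quarter theorem gives
\begin{equation}\label{high}
\im f(x)\ge\delta|f'(x)|/40 .
\end{equation}
In both cases we obtain (i), as well as
$$m_t(x)\varphi_x(r)\asymp|f(x)|^{-\beta}\,\varphi_{f(x)}\big(r|f'(x)|\big).$$
This implies (ii). Since $f(\overline B(x,r))\subset B(f(x),2r|f'(x)|)$, it also implies (iii), by the Markov property and (\ref{one}). \cqfd

We now introduce a discrete capacity, by the standard electrical construction on trees \cite{Ly,PP}. A \emph{square} is a set $Q=[i\ell,(i+1)\ell)\times[j\ell,(j+1)\ell)$, where $i,j$ are nonnegative integers and $\ell=\ell(Q)\in2^{\mathbb Z}$. We denote its centre by $z_Q$ and we set $p(Q)=\ell^\alpha((j+1)\ell)^{\beta-\alpha}$. If $Q'$ is one of the four children of $Q$ and $z\in Q$, then
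\begin{equation}\label{pQ}
2^{-\beta}p(Q)\le p(Q')\le2^{-\alpha}p(Q)\qquad\text{and}\qquad\varphi_z(\ell(Q))\le p(Q).
\end{equation}

Fix a compact set $A\subset E$, a square $Q_0$ that meets $A$, and an integer $N$. Let $\cT_N$ be the tree of the squares $Q\subset Q_0$ that meet $A$ and satisfy $\ell(Q)\ge2^{-N}\ell(Q_0)$. We define $e=e_N$ on $\cT_N$ by $e(Q)=p(Q)$ at the leaves, and elsewhere by
$$\frac1{e(Q)}=\frac1{p(Q)}+\frac1{\sum_{Q'}e(Q')},$$
where $Q'$ ranges over the children of $Q$ in $\cT_N$. For $Q\in\cT_N$, let $\mu_Q$ be the flow on the subtree rooted at $Q$ that has total mass $e(Q)$ and splits among children proportionally to $e$. We set
$$U_Q(R)=\sum_{R\subset S\subset Q}\frac{\mu_Q(S)}{p(S)}.$$
If $R'$ is a child of $R$, then $\mu_Q(R')/e(R')=\mu_Q(R)/e(R)-\mu_Q(R)/p(R)$. By induction,
\begin{equation}\label{flow}
\mu_Q(R')/e(R')=1-U_Q(R),\qquad\text{and}\qquad U_Q=1\ \text{ at the leaves.}
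\end{equation}
Let $\Cp_k$ be the capacity associated with the kernel $k(z,w)=|z-w|^{-\alpha}|z-\bar w|^{\alpha-\beta}$.

\begin{lemma}\label{tree}
We have $\limsup_{N\to\infty}e_N(Q_0)\le C\,\Cp_k(A)$.
\end{lemma}

\noindent{\bf Proof:} choose a point of $A$ in each leaf $R$ and give it the mass $\mu_{Q_0}(R)/e_N(Q_0)$. This defines a probability measure $\pi_N$ on $A$. By (\ref{flow}),
$$\sum_{S\in\cT_N}\pi_N(S)^2/p(S)=1/e_N(Q_0).$$
Fix $n$, and take $N$ so large that $p\le1/n$ at the leaves. For $z,w\in A\cap Q_0$, consider the last generation of $\cT_N$ at which the squares $S\ni z$ and $S'\ni w$ have intersecting closures. If they are not leaves, then $|z-w|\ge\ell(S)/2$. Since $|z-\bar w|\ge\max(|z-w|,\im z,\im w)$, we get in all cases
$$k(z,w)\wedge n\le C\,(p(S)p(S'))^{-1/2}.$$
A square touches at most nine squares of its generation. The inequality $2uv\le u^2+v^2$ thus yields $\iint(k\wedge n)\,d\pi_Nd\pi_N\le C/e_N(Q_0)$. We take a weak limit of $\pi_N$ along a subsequence realizing the limsup, and then let $n\to\infty$. \cqfd

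The next lemma provides the cover. Its potential is one-sided, because a curve that approaches the positive axis hides the points of the axis that lie behind it. One-sided potentials are familiar from the theory of Markov chains; see \cite{BPP,Sa}.

\begin{lemma}\label{cover}
Set $\eta_0=2^{-7\beta-4}$. Let $Q\in\cT_N$ satisfy $e(Q)<\eta_0\,p(Q)$. There are a family $\cS\subset\cT_N$ of disjoint subsquares of $Q$ that covers $A\cap Q$, and a measure $\nu$ carried by their centres, such that:
\begin{itemize}
\item[(i)] $\ell(R)\le2^{-8}\ell(Q)$ for all $R\in\cS$;
\item[(ii)] $\sum_{R\in\cS}e(R)\le2e(Q)$ and $\nu(Q)\le Ce(Q)$;
\item[(iii)] for all $R\in\cS$, with $x=z_R$,
$$\int_{\{\re w\ge\re x\}}\frac{\nu(dw)}{\varphi_x\big(|w-x|\vee10^3\ell(R)\big)}\ge1 .$$
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} write $\mu=\mu_Q$ and $U=U_Q$. Let $\cS$ consist of the maximal squares $R$ such that $U(R)\ge1/2$. By (\ref{flow}), they cover $A\cap Q$. If $R$ is at most seven generations below $Q$, then $U(R)\le8\cdot2^{7\beta}e(Q)/p(Q)<1/2$. This gives (i). The parent of $R\in\cS$ has $U<1/2$, so $e(R)\le2\mu(R)$ by (\ref{flow}). This gives the first part of (ii).

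For $R,R'\in\cS$, we set $h(R,R')=\sum_{R\cup R'\subset S\subset Q}1/p(S)$. This kernel is positive semi-definite, and we use the same letter for the associated bilinear form. We have
$$\sum_{R'\in\cS}h(R,R')\mu(R')=U(R)\in[1/2,1].$$
List $\cS$ as $R_1,\dots,R_n$ by nondecreasing real part of the centre. For $i=n,n-1,\dots,1$, define
$$v_i=\frac1{h(R_i,R_i)}\Big(1-\sum_{j>i}h(R_i,R_j)v_j\Big)_+ ,$$
and put $|v|=\sum_iv_i$. Then $\sum_{j\ge i}h(R_i,R_j)v_j\ge1$, with equality if $v_i>0$. Hence $h(v,v)\le2|v|$. By the Cauchy-Schwarz inequality,
$$|v|^2/4\le h(\mu,v)^2\le h(\mu,\mu)\,h(v,v)\le2e(Q)|v|,$$
so that $|v|\le8e(Q)$.

Let $S$ be the smallest square containing $R_i$ and $R_j$, and let $x,w$ be the centres of $R_i,R_j$. Then $|w-x|\vee10^3\ell(R_i)\le10^3\ell(S)$, so (\ref{pQ}) gives
$$h(R_i,R_j)\le\frac{1}{(1-2^{-\alpha})\,p(S)}\le\frac{C_0}{\varphi_x(|w-x|\vee10^3\ell(R_i))},\qquad C_0=\frac{10^{3\beta}}{1-2^{-\alpha}} .$$
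We let $\nu$ give mass $C_0v_j$ to the centre of $R_j$. \cqfd

\section{Size biased curves.}

For $x\in E$, let $\bP^x$ be the law of the solution of
$$dW_t=\sqrt\kappa\,dB_t+(8-\kappa)\re\big(1/f_t(x)\big)\,dt,\qquad t<T_x,$$
where $B$ is a Brownian motion. This is SLE$_\kappa(\kappa-8)$ with force point $x$ \cite{SW}. For $x\in\bH$ it is also called two-sided radial SLE \cite{LW,LZ}. It plays the role of the spine. The proof of Lemma \ref{confine} shows that $W$ has a limit at $T_x$, and we keep $W$ constant afterwards.

The family $(\bP^x)$ satisfies Brownian scaling. It is also strongly Markov: given $\cF_\sigma$, on $\{\sigma<T_x\}$, the process $W_{\sigma+\cdot}-W_\sigma$ has law $\bP^{f_\sigma(x)}$. If $\widetilde m$ is built from this shifted process, the chain rule gives
\begin{equation}\label{chain}
\frac{m_{\sigma+t}(w)}{m_\sigma(w)}=\frac{\widetilde m_t(f_\sigma(w))}{\widetilde m_0(f_\sigma(w))},\qquad\sigma<T_w,
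\end{equation}
and this ratio is invariant under scaling.

The first two lemmas are standard; we prove them in the form that we need. The first is the counterpart of the size-biasing identity in \cite{Du}.

\begin{lemma}\label{bias}
Let $\sigma\le\tau$ be stopping times and let $\Phi\ge0$ be $\cF_\tau$-measurable. On $\{\sigma<T_x\}$, the restrictions of $\bP$ and $\bP^x$ to $\cF_\sigma$ are equivalent, and
$$\bE\big[m_\tau(x)\,\Phi\mid\cF_\sigma\big]=m_\sigma(x)\,\bE^x\big[\Phi\,\un_{\{\tau<T_x\}}\mid\cF_\sigma\big].$$
\end{lemma}

\noindent{\bf Proof:} let $\zeta_n=n\wedge\inf\{t:|f_t(x)|\notin(1/n,n)\}$. Up to time $\zeta_n$, $m(x)$ is bounded above and away from $0$. By (\ref{ito}) and Girsanov's theorem, $\bP^x$ has density $m_{\zeta_n}(x)/m_0(x)$ on $\cF_{\zeta_n}$. This gives the identity with $\Phi\un_{\{\tau<\zeta_n\}}$ in place of $\Phi$. We conclude by monotone convergence, since $\zeta_n\uparrow T_x$. \cqfd

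\begin{lemma}\label{confine}
(i) $\bP^x$-a.s., $\tau(x,r)<T_x$ for all $r>0$.

(ii) There is a constant $\Lambda$ such that, if $x,w\in E$ and $|w|\ge\Lambda|x|$, then
$$\bP^x\big(m_t(w)\ge c\,m_0(w)\text{ for all }t<T_x\big)\ge1/2 .$$
\end{lemma}

\noindent{\bf Proof:} write $f=f_t(x)$ and $f'=f'_t(x)$, and use the clock $du=dt/|f|^2$. Let $x\in\bH$ and define $J$ by $\sinh J=\re f/\im f$. It\^o's formula gives, for a Brownian motion $\widetilde B$,
$$dJ=-(4-\tfrac\kappa2)\tanh J\,du+\sqrt\kappa\,d\widetilde B,\qquad|f|=e^{-2u}\im x\,\cosh J_u,$$
$$|f/f'|=\im x\,\cosh J_u\,\exp\Big(-4\int_0^u\cosh^{-2}J_v\,dv\Big).$$
For real $x$, we get instead
$$|f|=|x|\exp\big(-(6-\tfrac\kappa2)u+\sqrt\kappa\widetilde B_u\big),\qquad f'=e^{-2u}.$$
In both cases $|f|$ stays away from $0$ and $\infty$ while $u$ is bounded, so $t\uparrow T_x$ corresponds to $u\to\infty$. Since $\kappa<8$, the diffusion $J$ is positive recurrent, and in both cases $\liminf|f/f'|=0$. Thus (i) follows from Lemma \ref{koebe}(i).

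The drift of $J$ points towards $0$, so $|J_u|\le|J_0|+2\sqrt\kappa\sup_{v\le u}|\widetilde B_v|$. Hence, in both cases,
$$|f|\le|x|\exp\Big(-2u+2\sqrt\kappa\sup_{v\le u}|\widetilde B_v|\Big).$$
Now $T_x=\int_0^\infty|f|^2du$, the total variation of $g_t(x)$ is $2\int_0^\infty|f|\,du$, and $W_t=g_t(x)-f$. So $W$ converges at $T_x$. Moreover, there is a constant $\lambda$ such that, with probability at least $1/2$,
$$T_x\le\lambda^2|x|^2\qquad\text{and}\qquad\sup|W|\le\lambda|x| .$$
Set $\Lambda=10\lambda$. On this event, the Loewner equation shows that $|w|/2\le|f_t(w)|\le2|w|$ for $t<T_x$. Thus $\int_0^{T_x}2|f_t(w)|^{-2}dt\le1$. This integral bounds the absolute values of $\log|f_t'(w)|$ and $\log(\im f_t(w)/\im w)$, and (ii) follows. \cqfd

\begin{lemma}\label{single}
Let $\sigma$ be a stopping time and let $r,\eta>0$. On $\{\delta_\sigma(x)\ge100r\}$,
$$\bP^x\big(m_{\tau(x,r)}(x)\,\varphi_x(r)\le\eta\mid\cF_\sigma\big)\le C\eta .$$
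\end{lemma}

\noindent{\bf Proof:} by Lemmas \ref{bias} and \ref{confine}(i), the left side is at most
$$\frac{\eta\;\bP(\tau(x,r)<T_x\mid\cF_\sigma)}{m_\sigma(x)\varphi_x(r)} .$$
We apply (\ref{enter}) and Lemma \ref{koebe}(iii). \cqfd

We next show that a point $w$ near $x$ has a fixed chance to remain accessible during the whole approach to $x$. The statement is close in spirit to the correlation inequality for Green functions of G. Lawler and W. Zhou \cite{LZ}.

\begin{lemma}\label{visible}
There is a constant $c_1\in(0,1)$ with the following property. Let $x,w\in E$ satisfy $0\le\re x\le\re w$ and $r=|w-x|>0$. For a stopping time $\sigma$, on $\{\delta_\sigma(x)\ge10^4r\}$,
$$\bP^x\Big(m_t(w)\ge\frac{c_1}{\varphi_x(r)}\ \text{ for all }t\in[\tau(x,100r),T_x)\ \Big|\ \cF_\sigma\Big)\ge c_1 .$$
\end{lemma}

\noindent{\bf Proof:} \emph{Step 1: reduction to a compact set of configurations.} Set $\tau=\tau(x,100r)$ and $f=f_\tau$. By Lemma \ref{single}, with conditional probability at least $1/2$ we have $m_\tau(x)\varphi_x(r)\ge c$. We argue on this event. By Lemma \ref{koebe},
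$$m_\tau(w)\ge c/\varphi_x(r)\qquad\text{and}\qquad q:=r|f'(x)|/|f(x)|\in[2q_0,1/25],$$
for a constant $q_0>0$. Set $x'=f(x)/|f(x)|$ and $w'=f(w)/|f(x)|$. By Koebe's growth theorem, $q/2\le|w'-x'|\le2q$. Let $\mathcal C$ be the compact set of pairs $(x',w')\in E^2$ such that $|x'|=1$, $q_0\le|w'-x'|\le1/2$, and
$$\im x'\ge q_0\qquad\text{or}\qquad\big(\re x'\ge0\ \text{ and }\ |\arg(w'-x')|\le3\pi/4\big).$$
We claim that our pair belongs to $\mathcal C$.

If $\im x>10r$, then (\ref{high}) gives $\im x'\ge q$. Otherwise, $f$ is univalent and omits $0$ on $B(\xi,90r)$, where $\xi=\re x$. In particular $\xi>0$, so $f(\xi)>0$ and $0<90rf'(\xi)\le4f(\xi)$. The growth theorem gives
$$|f(x)-f(\xi)|\le\tfrac9{64}\cdot90rf'(\xi)<f(\xi),$$
whence $\re x'>0$. The segment $[x,w]$ lies in $\overline B(\xi,11r)$, where the rotation theorem gives $|\arg f'|\le4\arcsin(11/90)<\pi/4$. Since $|\arg(w-x)|\le\pi/2$, the claim follows.

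By (\ref{chain}), scaling and the Markov property, it remains to prove that
\begin{equation}\label{compact}
\bP^{x}\big(m_t(w)\ge c\,m_0(w)\text{ for all }t<T_x\big)\ge c\qquad\text{for all }(x,w)\in\mathcal C .
\end{equation}

\emph{Step 2: proof of (\ref{compact}).} Fix $(x_0,w_0)\in\mathcal C$. If $x_0\in\bH$, choose a simple polygonal path in $\bH$ from $0$ to $x_0$ that avoids $w_0$. Otherwise $x_0=1$ and $w_0\notin[0,1]$; we then choose a circular arc from $0$ to $1$ so flat that $w_0$ lies outside the closed region below it.

In both cases the path has a continuous driving function $W^0$ on $[0,T_{x_0}]$, and $w_0$ is not in its final hull. So $f_t(x_0)\to0$ as $t\uparrow T_{x_0}$, while $f_t(w_0)$ stays away from $0$. Pick $t_0<T_{x_0}$ such that $|f_{t_0}(w_0)|>\Lambda|f_{t_0}(x_0)|$.

Solutions of the Loewner equation depend continuously on the driving function and on the initial point. Hence there are $b>0$, a uniform neighbourhood $\mathcal U$ of $W^0$ on $[0,t_0]$, and a neighbourhood $\mathcal N$ of $(x_0,w_0)$ in $\mathcal C$, such that for $W\in\mathcal U$ and $(x,w)\in\mathcal N$,
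$$|f_{t_0}(w)|>\Lambda|f_{t_0}(x)|,\qquad m_{t_0}(x)\ge b\,m_0(x),\qquad\inf_{t\le t_0}m_t(w)\ge b\,m_0(w).$$
By Lemma \ref{bias}, $\bP^x(\mathcal U)\ge b\,\bP(\mathcal U)$, and this is positive because Wiener measure has full support. Applying Lemma \ref{confine}(ii) after time $t_0$, we get (\ref{compact}) on $\mathcal N$, with a constant depending on $\mathcal N$. Finitely many such neighbourhoods cover $\mathcal C$. \cqfd

We can now bound the probability that the spine is thin. For a finitely supported measure $\nu$ on $E$, we set
$$V_t=\int m_t(w)\,\nu(dw).$$

\begin{proposition}\label{thin}
For every $\varepsilon>0$ there is $\theta=\theta(\varepsilon,\kappa)>0$ with the following property. Let $x\in E$ with $\re x\ge0$, let $0<s\le b$, and let $\nu$ be a finitely supported measure on $E\cap\overline B(x,b)$ such that
$$\int_{\{\re w\ge\re x\}}\frac{\nu(dw)}{\varphi_x(|w-x|\vee s)}\ge1 .$$
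Then, for a stopping time $\sigma$, on $\{\delta_\sigma(x)\ge10^4b\}$,
\begin{equation}\label{thineq}
\bP^x\big(V_t<\theta\text{ for all }t\in[\sigma,\tau(x,100s)]\ \big|\ \cF_\sigma\big)\le\varepsilon .
\end{equation}
\end{proposition}

\noindent{\bf Proof:} restricting $\nu$ decreases $V$, so we may assume that $\nu$ is carried by $\{\re w\ge\re x\}$. Let $a\in(0,1/2)$, to be chosen below, and set $a'=100^\beta a$. We distinguish two cases.

\emph{Case 1: $\nu(\overline B(x,r))\ge a\varphi_x(r)$ for some $r\in[s,b]$.} At time $\tau=\tau(x,100r)$, Lemma \ref{koebe}(i) gives $V_\tau\ge c\,a\,\varphi_x(100r)\,m_\tau(x)$. By Lemma \ref{single}, the left side of (\ref{thineq}) is at most $C\theta/a$.

\emph{Case 2: $\nu(\overline B(x,r))<a\varphi_x(r)$ for all $r\in[s,b]$.} The same inequality then holds for all $r\ge s$. We call \emph{weight} the measure $\nu(dw)/\varphi_x(|w-x|\vee s)$. The disc $\overline B(x,s)$ has weight at most $1/2$, and each annulus
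$$\{100^js<|w-x|\le100^{j+1}s\},\qquad j\ge0,$$
has weight at most $a'$. We keep either the even or the odd annuli, so as to retain a weight of at least $1/4$. Starting from the outside, we group consecutive retained annuli into blocks $D_1,\dots,D_n$, each of weight in $[a',2a')$, until less than $a'$ is left. Then $n\ge1/(8a')-1$.

Let $r_i\in[s,b)$ be the inner radius of $D_i$. Set $\sigma_0=\sigma$ and $\sigma_i=\tau(x,100r_i)$. Successive blocks are separated by a discarded annulus. So every atom $w\in D_i$ of $\nu$ satisfies
$$\delta_{\sigma_{i-1}}(x)\ge10^4|w-x|\qquad\text{and}\qquad\tau(x,100|w-x|)\le\sigma_i\le\tau(x,100s)<T_x .$$
Let $X_i\in[0,1]$ be the proportion of the weight of $D_i$ carried by the atoms $w$ such that $m_{\sigma_i}(w)\ge c_1/\varphi_x(|w-x|)$. It is $\cF_{\sigma_i}$-measurable, and $V_{\sigma_i}\ge c_1a'X_i$. Lemma \ref{visible} gives $\bE^x[X_i\mid\cF_{\sigma_{i-1}}]\ge c_1$, and therefore
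$$\bP^x\big(X_i\ge c_1/2\mid\cF_{\sigma_{i-1}}\big)\ge c_1/2 .$$
If $\theta\le c_1^2a'/2$, the left side of (\ref{thineq}) is thus at most $(1-c_1/2)^n$.

We first choose $a$ so small that this last bound is at most $\varepsilon$. We then choose $\theta\le c_1^2a'/2$ so small that the bound of Case 1 is at most $\varepsilon$. \cqfd

\section{Proof of Theorem \ref{main}.}

By Choquet's capacitability theorem, $\bP(\gamma\cap A\ne\emptyset)$ is the supremum of the hitting probabilities of the compact subsets of $A$. By inner regularity of measures, the same holds for $\Cp(A)$. So we assume that $A$ is compact.

\medskip
\noindent\emph{The lower bound.} Let $r<\dist(0,A)$ and $z\in A$. Lemmas \ref{bias}, \ref{confine}(i) and \ref{koebe}(ii) give
$$|z|^{-\beta}=\bE[m_{\tau(z,r)}(z)]\le C\,\bP(\dist(z,\gamma)\le r)/\varphi_z(r).$$
For a probability measure $\mu$ on $A$, set
$$Z=\int|z|^\beta\varphi_z(r)^{-1}\un_{\{\dist(z,\gamma)\le r\}}\,\mu(dz).$$
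Then $\bE[Z]\ge c$. Since $|z-\bar w|\le3(|z-w|\vee\im w)$ and $\Gamma\ge1$, (\ref{two}) gives $\bE[Z^2]\le C\iint\Gamma\,d\mu\,d\mu$. By the Cauchy-Schwarz inequality, $\bP(\dist(A,\gamma)\le r)\ge c\Cp(A)$. We let $r\to0$ and use that $\gamma$ is closed.

\medskip
\noindent\emph{The upper bound in a square.} Fix $Q_0$ and $N$ as in Section 2. We claim that there is $C_*$, depending only on $\kappa$, such that for every $Q\in\cT_N$ and every stopping time $\sigma$,
\begin{equation}\label{ind}
\bP\big(\gamma\cap A\cap Q\ne\emptyset\mid\cF_\sigma\big)\le C_*\,m_\sigma(z_Q)\,e(Q)\quad\text{on }\{\delta_\sigma(z_Q)\ge10^5\ell(Q)\}.
\end{equation}
If $e(Q)\ge\eta_0p(Q)$, then Lemma \ref{koebe}(iii) and (\ref{pQ}) give (\ref{ind}) with some constant $C_1$ in place of $C_*$. This covers the leaves. We proceed by induction towards the root.

Assume that $e(Q)<\eta_0p(Q)$ and that (\ref{ind}) holds for the strict descendants of $Q$. Take $\cS$ and $\nu$ from Lemma \ref{cover}. Let $\varepsilon>0$ and let $\theta$ be given by Proposition \ref{thin}. We work on the event in (\ref{ind}), where $m_\sigma(z_R)\asymp m_\sigma(z_Q)$ for all $R\in\cS$. We set
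$$\rho=\inf\{t\ge\sigma:V_t\ge\theta\}.$$
The process $V$ is right-continuous, and Lemma \ref{bias} gives $\bE[V_\rho\mid\cF_\sigma]\le V_\sigma$. By Lemma \ref{cover}(ii),
\begin{equation}\label{thick}
\bP(\rho<\infty\mid\cF_\sigma)\le V_\sigma/\theta\le C_2\,\theta^{-1}m_\sigma(z_Q)\,e(Q).
\end{equation}

Next, fix $R\in\cS$ and set
$$x=z_R,\qquad s=10^3\ell(R),\qquad b=4\ell(Q),\qquad\tau=\tau(x,10^5\ell(R)).$$
Lemma \ref{cover}(i) gives $s\le b$, and we have $\delta_\sigma(x)\ge(10^5-1)\ell(Q)\ge10^4b$. In particular $\tau\ge\sigma$. By Lemma \ref{cover}(iii), Proposition \ref{thin} applies. If $\gamma$ meets $R$, then $\tau<T_x$ by (\ref{enter}), and $\delta_\tau(x)=10^5\ell(R)$. We apply in turn the induction hypothesis at time $\tau$, Lemma \ref{bias} and Proposition \ref{thin}:
\begin{align*}
\bP\big(\gamma\cap A\cap R\ne\emptyset,\ \rho=\infty\mid\cF_\sigma\big)
&\le C_*\,e(R)\,\bE\big[m_\tau(x)\un_{\{\rho>\tau\}}\mid\cF_\sigma\big]\\
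&=C_*\,e(R)\,m_\sigma(x)\,\bP^x(\rho>\tau\mid\cF_\sigma)\\
&\le\varepsilon\,C_*\,e(R)\,m_\sigma(x).
\end{align*}
We sum over $R\in\cS$, use Lemma \ref{cover}(ii) and add (\ref{thick}). This gives
$$\bP\big(\gamma\cap A\cap Q\ne\emptyset\mid\cF_\sigma\big)\le\big(C_2\theta^{-1}+C_3\,\varepsilon\,C_*\big)\,m_\sigma(z_Q)\,e(Q),$$
where $C_2$ and $C_3$ depend only on $\kappa$. We take $\varepsilon=1/(2C_3)$, which determines $\theta$, and then $C_*=\max(C_1,2C_2/\theta)$. This closes the induction and proves (\ref{ind}).

\medskip
\noindent\emph{The upper bound in general.} The set $A_j\cap\{\re z\ge0\}$ is covered by a bounded number of squares $Q_0$ of side $2^{j-18}$ that meet it. Each satisfies $\delta_0(z_{Q_0})=|z_{Q_0}|\ge10^5\ell(Q_0)$ and $m_0(z_{Q_0})\asymp2^{-j\beta}$. We apply (\ref{ind}) to $A_j$ with $\sigma=0$, let $N\to\infty$ and use Lemma \ref{tree}. The other half of $A_j$ is handled by the symmetry $z\mapsto-\bar z$. Since $\Gamma\asymp2^{j\beta}k$ on $A_j\times A_j$, we obtain
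\begin{equation}\label{annulus}
\bP(\gamma\cap A_j\ne\emptyset)\le C2^{-j\beta}\Cp_k(A_j)\le C\Cp(A_j).
\end{equation}
The upper bound now follows from a union bound and from the inequality
\begin{equation}\label{add}
\Cp(A)\ge c\,\min\Big(1,\sum_{j}\Cp(A_j)\Big),
\end{equation}
which we prove for every Borel set $A\subset E$.

Let $I$ be a finite nonempty set of indices of the same parity such that $\Cp(A_j)>0$ for $j\in I$. Set $\Sigma=\sum_{j\in I}\Cp(A_j)$. For $j\in I$, choose a measure on $A_j$ of mass $\Cp(A_j)$ and of energy at most $2\Cp(A_j)$. If $|w|\ge2|z|$, then $\Gamma(z,w)\le3^\beta$. So the sum of these measures has mass $\Sigma$ and energy at most $2\Sigma+3^\beta\Sigma^2$. Hence $\Cp(A)\ge\Sigma/(2+3^\beta\Sigma)$, which implies (\ref{add}) and completes the proof of (\ref{maineq}).

Finally, $\Gamma$ is comparable to $|z-w|^{-\alpha}$ on each compact subset of $\bH$, and to $|z-w|^{-\beta}$ on each compact subset of $\bR\setminus\{0\}$. This gives the last assertion of the theorem. \cqfd

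\noindent{\bf Proof of Corollary \ref{cor}:} (i) If the series converges, we apply (\ref{maineq}) and the Borel-Cantelli lemma. Suppose that it diverges. The map $z\mapsto-1/z$ preserves $\Gamma$. It also preserves the law of the range of $\gamma$, by the reversibility theorems of \cite{Zh08} for $\kappa\le4$ and of \cite{MS} for $4<\kappa<8$. Let $A'$ be the image of $A$. It suffices to show that $0$ is a.s.\ a limit point of $\gamma\cap A'$.

By (\ref{maineq}) and (\ref{add}), $\gamma$ meets $A'\cap B(0,r)$ with probability at least $c$, for every $r>0$. So the event in question has probability at least $c$. As $\gamma$ tends to $\infty$ and does not return to $0$, this event a.s.\ coincides with $\{\inf\{t:\gamma(t)\in A'\}=0\}$. Blumenthal's zero-one law applies.

(ii) We follow Peres \cite{Pe}. In a square containing $H$, keep each half-open dyadic subsquare independently with probability $2^{-a}$. Let $F(a)$ be the set of points all of whose dyadic squares are kept. By \cite{Ly,PP,Pe}, $\bP(F(a)\cap D\ne\emptyset)$ is comparable to $\Cp_a(D)$, uniformly over Borel sets $D\subset H$. By Theorem \ref{main}, $\gamma^i$ and $F(1-\kappa_i/8)$ therefore hit such sets with comparable probabilities.

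Conditioning on the other sets, we replace the curves one at a time by independent sets $F(1-\kappa_i/8)$. The intersection of these sets has the law of $F(a)$, which proves the estimate. A disc has positive $a$-capacity iff $a<2$, which gives the last assertion.

(iii) Consider a finite union of curves from $0$ to $\infty$ in $\bH$. Its right frontier is the part in $\bH$ of the boundary of the complementary component adjacent to $(0,\infty)$. We use two results of \cite{LSW}. First, SLE$_{8/3}$ and the Brownian excursion each avoid, with positive probability, any given simple arc joining a point of $\bH$ to $(0,\infty)$ within $\bH$. Second, the filled union of eight independent SLE$_{8/3}$ has the same law as the filled union of five independent excursions.

For either model, the right frontier of a union of independent copies is contained in the union of their right frontiers. Conversely, suppose that the right frontier of the first copy contains a point $z\in A$. By local connectedness, $z$ is joined to $(0,\infty)$ by an arc in the component to the right of that copy. With positive conditional probability the other copies avoid this arc, and $z$ then lies on the right frontier of the union.

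So one copy and a finite union of copies have right frontiers with the same polar sets. By the second result, the right frontier of the excursion has the same polar sets in $\bH$ as the simple curve SLE$_{8/3}$. We conclude by Theorem \ref{main}. \cqfd

\end{document}
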